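# Integral local Shimura varieties are formal schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Scholze's conjecture that integral local Shimura varieties are represented by normal flat formal schemes, for all local Shimura data, all quasi-parahoric levels and all primes. We also prove the conjecture of Gleason and Pappas–Rapoport that their completed local rings are those of the local models.

## 1. Introduction

Put $k=\overline{\mathbb F}_p$ and $\breve{\mathbb Z}_p=W(k)$, with Frobenius $\sigma$. Let $(G,b,\mu)$ be a local Shimura datum. Thus $G$ is reductive over $\mathbb Q_p$, $\mu$ is a conjugacy class of minuscule cocharacters with reflex field $E$, and $[b]\in B(G,\mu^{-1})$. Let $\mathcal G$ be a quasi-parahoric model of $G$, and put $O=O_{\breve E}$.

The *integral local Shimura variety* $\mathcal M=\mathcal M^{\rm int}_{\mathcal G,b,\mu}$ is the v-sheaf over $\operatorname{Spd}O$ of $\mathcal G$-shtukas bounded by $\mu$ and framed by $b$ [SW, §25.1]. Let $M$ be the local model of $(\mathcal G,\mu)$ over $O$.

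**Theorem 1.1.** *For every $p$ and every $(\mathcal G,b,\mu)$ as above, the following hold.*

**(A)** *There is a unique normal formal scheme $\mathscr M$, flat and locally formally of finite type over $O$, with $\mathscr M^\diamond\cong\mathcal M$.*

**(B)** *For each $x\in\mathscr M(k)$ there are $y\in M(k)$ and an $O$-isomorphism $\widehat{\mathcal O}_{\mathscr M,x}\cong\widehat{\mathcal O}_{M,y}$.*

Part (A) is Scholze's conjecture, as stated in [PR2, §2.5]. Part (B) proves [PR1, Conj. 3.3.5] and the minuscule case of [Gl, Conj. 1] at $k$-points.

**Previous results.**

- Scholze–Weinstein [SW] proved (A) for EL data and many PEL data, using Rapoport–Zink spaces.
- Pappas–Rapoport [PR2] proved (A) and (B) for data of abelian type when $p\ne2$, and for certain groups of types A and C when $p=2$. Shen–Wu [ShW] also obtain (A) at $p=2$ for data coming from global Shimura data of abelian type.
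- At hyperspecial level, Ito [It] determined the formal completions of $\mathcal M$ for all groups, extending Bartling [Ba]. The work of Gardner–Madapusi [GM] and Lee–Madapusi [LM] gives another approach to Rapoport–Zink spaces at that level, and I claim no novelty there.
- For parahorics contained in a hyperspecial subgroup, Takaya [Ta] proved that the formal completions are representable.

To my knowledge, the theorem is new at non-hyperspecial level outside abelian type, that is, for $E_6$, $E_7$, trialitarian $D_4$ and mixed type $D_n$. It also settles the remaining cases at $p=2$. The proof allows wild ramification and uses no $p$-divisible groups.

**Corollary 1.2.** *Let $\mathscr S$ be a canonical integral model of a Shimura variety with parahoric level, in the sense of [PR1, Conj. 4.2.2]. Its completed local rings at $k$-points are completed local rings of the local model.*

Indeed, by definition these rings are normal and represent formal completions of integral local Shimura varieties. Such models exist in Hodge type for all $p$, including $p=2$ [PR1, DHKZ].

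**Method.** In §3 we give a normal form for shtukas with a prescribed point of $M$. It depends on the choice of one matrix of Witt vectors. The main task is to choose this matrix in families over the singular scheme $M$. In §4 we construct it, up to an integral factor, on a resolution, and descend it by a loop-rotation argument. In §5 we correct the integral factor. This presents $\mathcal M$ locally as the quotient of a formal scheme by a formal group, and §6 constructs the quotient.

Several ideas are borrowed. The torsors $\Xi$ below appear in [Gl]. Witt frames are modelled on the displays of Kisin–Pappas [KP]. The ideal $\widehat W$ comes from Zink [Zi], and the use of $W/\widehat W$ from the theory of sheared Witt vectors (see [HL]). Weil restrictions and the splitting models of Pappas–Rapoport are used as in [AGLR]. The twist in §4.3 is analogous to the inverse Cartier transform of Ogus–Vologodsky.

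## 2. Preliminaries

Pappas–Rapoport [PR2, §4] show that at quasi-parahoric level $\mathcal M$ is a disjoint union of quotients of parahoric-level spaces with the same local model. The quotients are by finite groups that permute components freely. So we assume that $\mathcal G$ is parahoric. We allow $O$ to be the ring of integers of any finite extension of $\breve E$.

### 2.1. Test rings

A *test ring* is a product $S=\prod_i C_i^+$ of open bounded valuation subrings of algebraically closed nonarchimedean fields over $O$, of characteristic $0$ or $p$. It has the $\varpi$-adic topology for a family $\varpi=(\varpi_i)$ of pseudo-uniformizers dividing $p$. These "products of points" form a basis of the v-topology, so we treat v-sheaves as functors on test rings.

Let $\mathfrak m\subset S$ be the ideal of topologically nilpotent elements, and put
$$\bar S=S/\mathfrak m,\qquad A=W(S^\flat),\qquad \mathfrak n=\bigcup_\varpi[\varpi^\flat]A,\qquad \bar A=A/\mathfrak n .$$
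Here $\varpi$ runs over pseudo-uniformizers, and $x^\flat$ denotes a compatible system of $p$-power roots of $x$. Let $\phi$ be the Frobenius of $A$. The kernel of $\theta:A\to S$ is generated by $\xi=p-[p^\flat]$. Put $\xi_1=\phi^{-1}(\xi)$.

The ring $\bar A$ is $p$-torsion-free [It, Lemma 2.1.2], with $p$-adic completion $W(\bar S)$. Hence integrality in $\bar A[1/p]$ can be tested in $W(\bar S)[1/p]$. Both $\xi$ and $\xi_1$ map to $p\in\bar A$, so $\xi_1A\cap\mathfrak n=\xi_1\mathfrak n$.

The ring $W(S)$ is $p$-torsion-free, with Frobenius $F$ and Verschiebung $V$. Let $\theta_\infty:A\to W(S)$ be the Frobenius-equivariant lift of $\theta$, and put $\vartheta=\theta_\infty\phi$. We have $\theta_\infty(\xi)=p-[p]=V(u_0)$ with $u_0\in W(\mathbb Z_p)^\times$. Moreover
$$\vartheta(\xi)=pu_0,\qquad \vartheta^{-1}(VW(S))=\xi_1A,\qquad \vartheta(\mathfrak n)=\bigcup_\varpi[\varpi]W(S).\tag{2.1}$$
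The last equality follows factor by factor from the almost surjectivity of $\theta_\infty$ [BMS, Lemma 3.23].

For $\mathfrak a=\varpi S$, let $\widehat W(\mathfrak a)$ be the ideal of Witt vectors whose coordinates lie in $\mathfrak a$ and tend to $0$. Let $\widehat W$ be the union of these ideals. For $x,y\in W(\mathfrak a)$,
$$x-y\in\widehat W\iff x_i-y_i\to0.\tag{2.2}$$
Indeed, by weighted homogeneity, the $i$-th coordinate of $x\pm y$ modulo $\mathfrak a^n$ depends only on the coordinates with index in $[i-n,i]$.

For an ideal $\mathfrak a$ of a ring $B$, write $\mathcal G(\mathfrak a)=\ker(\mathcal G(B)\to\mathcal G(B/\mathfrak a))$. Fix étale coordinates on $\mathcal G$ along the identity. For henselian $\mathfrak a$ they give a bijection $\mathcal G(\mathfrak a)\cong\mathfrak a^{\oplus d}$, where $d=\dim G$, compatibly with quotients. For $a\in\mathcal G(\mathfrak m)$, let $[a]\in\mathcal G(\widehat W)$ be its coordinatewise Teichmüller lift. Let $\widehat{\mathcal G}$ be the formal group with $\widehat{\mathcal G}(S)=\mathcal G(\mathfrak m)$.

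### 2.2. Known results

**(K1)** [SW, Prop. 18.4.1] The functor $\diamond$ is fully faithful on normal flat formal $O$-schemes locally formally of finite type.

**(K2)** [AGLR, GL] The scheme $M$ is flat, projective and normal, with reduced special fibre. It represents the closure of the Schubert variety of $\mu$ in $\mathrm{Gr}_{\mathcal G}=L\mathcal G/L^+\mathcal G$, and $L^+\mathcal G$ acts on it through $\mathcal G$. The perfection of $M_k$ is the admissible locus in the Witt flag variety $\mathrm{Fl}$, compatibly with specialization. Passing to the adjoint group does not change $M$.

For $g\in\mathcal G(A[1/\xi])$, let $\ell(g)\in\mathrm{Gr}_{\mathcal G}(S)$ be the class of $g^{-1}$, and let $\bar g$ be the image of $g$ in $G(\bar A[1/p])$. For $\beta\in G(\bar A[1/p])$, define $\ell(\beta)\in\mathrm{Fl}(\bar S)$ in the same way.

**(K3)** [An; Gl, §2; see also It, §5] Each $m\in M(S)$ equals $\ell(g)$ for some $g$, unique up to left multiplication by $\mathcal G(A)$. The set $\mathcal M(S)$ is the quotient of
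$$\{(g,\rho):\ \ell(g)\in M(S),\ \rho\in G(\bar A[1/p]),\ \bar g=\rho^{-1}b\phi(\rho)\}$$
by the free action $h(g,\rho)=(hg\phi(h)^{-1},\rho h^{-1})$ of $\mathcal G(A)$. Here $\rho$ is the reduction of the framing. The framing is recovered from it by iterating $\rho\mapsto b\phi(\rho)g^{-1}$.

**(K4)** [Gl, §2; PR2, §3] The affine Deligne–Lusztig variety $X=\{\rho\in\mathrm{Fl}:\ell(\rho^{-1}b\phi(\rho))\in M_k\}$ is a perfect scheme, locally perfectly of finite type. The class of $\rho$ defines a map $\mathrm{sp}:\mathcal M(S)\to X(\bar S)$. There is an injection $X^\diamond\to\mathcal M$ on which $\mathrm{sp}$ is reduction modulo $\mathfrak m$. Every map $U^\diamond\to\mathcal M$, with $U$ a perfect $k$-scheme, comes from a map $U\to X$.

Call $\beta\in G(\bar A[1/p])$ and $m\in M(S)$ *compatible* if $m$ reduces to $\ell(\beta)$. For such a pair put
$$\Xi(\beta,m)=\{g:\ \ell(g)=m,\ \bar g=\beta\}.$$
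This is a torsor under left multiplication by $\mathcal G(\mathfrak n)$. It is nonempty because, if $\ell(g)=m$, then $\beta\bar g^{-1}$ lies in $\mathcal G(\bar A)$ and lifts to $\mathcal G(A)$.

**Lemma 2.1.** *Suppose $\ell(g)\in M(S)$. For every $\xi$-torsion-free $A$-algebra $B$ and ideal $\mathfrak a\subset B$, we have $g\,\mathcal G(\xi\mathfrak a)g^{-1}\subset\mathcal G(\mathfrak a)$.*

*Proof.* Let $\mathcal G_\xi$ be the dilatation of $\mathcal G_A$ in the identity modulo $\xi$. Its reduction is $\mathbb A^d_S$, and $\mathcal G_\xi(A)=\mathcal G(\xi A)$ surjects onto $S^d$.

For $f\in\mathcal O(\mathcal G)$, the function $h\mapsto f(ghg^{-1})$ lies in $\mathcal O(\mathcal G_\xi)[1/\xi]$. It takes values in $A$ on $\mathcal G(\xi A)$, since this group fixes $\ell(g)$. A polynomial vanishing on $S^d$ is zero, so the function has no pole. Thus conjugation extends to a homomorphism $\mathcal G_\xi\to\mathcal G_A$. Evaluate it on $\mathcal G_\xi(\mathfrak a)=\mathcal G(\xi\mathfrak a)$. ∎

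### 2.3. Two reductions

**Lemma 2.2** (cf. [PR2, §5]). *It suffices to prove Theorem 1.1 for adjoint $G$.*

*Proof.* Let $f:\mathcal G\to\mathcal G'$ be the map to the adjoint parahoric. The map $\mathrm{Fl}\to\mathrm{Fl}'$ is an isomorphism on each component. On such a component, $X$ is empty or equals the preimage of $X'$. So $X\to X'$ is a local isomorphism, and it suffices to show that $f$ identifies the fibres of $\mathrm{sp}$.

The fibre over the class of $\rho$ is $\bigl(\coprod_m\Xi(\beta,m)\bigr)/\mathcal G(\mathfrak n)$, where $\beta=\rho^{-1}b\phi(\rho)$. The group $\mathcal G'$ acts on $\mathcal G$ by conjugation. This preserves the condition $\ell(g)\in M$, as one checks on geometric fibres. Since $\phi$ contracts $\mathfrak n$, the maps $h\mapsto h\phi(h)^{-1}$ and $h\mapsto h^{-1}\phi(h)$ are bijections of $\mathcal G(\mathfrak n)$ and of $\mathcal G'(\mathfrak n)$.

For surjectivity, write an element of the target as $h^{-1}\phi(h)f(g)$ with $h\in\mathcal G'(\mathfrak n)$. It is equivalent to $f({}^{\phi(h)}g)$.

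For injectivity, suppose $f(g_1)=hf(g_2)\phi(h)^{-1}$. Then $g_1=\kappa\cdot{}^{\phi(h)}g_2$ with $\kappa\in\mathcal G(\mathfrak n)$ and $f(\kappa)=h\phi(h)^{-1}$. Write $\kappa=\tilde h\phi(\tilde h)^{-1}$. Then $f(\tilde h)=h$, so $g_1=\tilde hg_2\phi(\tilde h)^{-1}$. ∎

From now on $G$ is adjoint.

**Lemma 2.3.** *There are a finite Galois extension $L/\mathbb Q_p$ with $O\subset O':=O_{\breve L}$ and a split reductive model $H$ of $G_L$ with the following property. The natural map extends to*
$$\mathcal G\to\mathcal H:=\operatorname{Res}_{O_L/\mathbb Z_p}H,$$
*and this homomorphism is injective on Lie algebras modulo $p$.*

*Proof.* Over $\breve{\mathbb Q}_p$ the group $G$ is quasi-split. Choose a rational point $x$ defining $\mathcal G$, in an apartment whose maximal torus $T$ is defined over $\mathbb Q_p$. Use a Chevalley–Steinberg origin. By [BT, §§4.3–4.6], the following pieces generate $\mathcal G(\breve{\mathbb Z}_p)$, and their Lie algebras sum to that of $\mathcal G$.

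- The bounded subgroup of the induced torus $T$. Its Lie algebra is a product of rings of integers.
- For a root $a$ that is neither multipliable nor divisible, the parameters $c$ with $v(c)\ge-a(x)$.
- For a multipliable root $a$, the pairs $(c,c')$ in a quadratic extension with $c'+\bar c'=c\bar c$ and $v(c')\ge-2a(x)$. Let $-2\delta\le0$ be the largest valuation of an element of trace one. These pairs satisfy $v(c)\ge-a(x)+\delta$. The Lie algebra is cut out by the same two inequalities and $c'+\bar c'=0$.

The last case occurs in absolute components of type $A_{2j}$, where $c$ and $\bar c$ are coordinates on the root groups of $e_i-e_0$ and $e_0-e_{-i}$. Move $x$ to a point $x'$ by adding $\delta e_0^\vee$ in each such component. This changes the values of these roots by $-\delta$ and $+\delta$, and leaves the other roots unchanged.

Take $L$ so large that $T$ splits and $x'$ is hyperspecial, with model $H$. The list shows that $\mathcal G(\breve{\mathbb Z}_p)\subset H(O')$, so the homomorphism exists [BT, 1.7.6]. It also shows that $\operatorname{Lie}\mathcal G_{\breve{\mathbb Z}_p}=\operatorname{Lie}G_{\breve{\mathbb Q}_p}\cap\operatorname{Lie}H_{O'}$, which gives injectivity modulo $p$. ∎

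The image of $\mu$ is minuscule, and we get a map $M\to M_{\mathcal H}$ of local models over $O$. Fix a closed immersion $H\subset\mathrm{GL}_{n_0}$. It gives $\mathcal H\subset\mathrm{GL}_n$, and we use this to view points of $\mathcal G$ and $\mathcal H$ as matrices.

## 3. A normal form

Fix a compatible pair $(\beta,m)$. Put $\Xi=\Xi(\beta,m)$ and
$$\Upsilon=\Upsilon(\beta,m)=\mathcal G(\widehat W)\,\vartheta(\Xi)\subset G(W(S)[1/p]).$$
This is a $\mathcal G(\widehat W)$-torsor. By Lemma 2.1, $\mathcal G(\xi_1\mathfrak n)$ acts on $\Xi$ by $h*g=hg\phi(h)^{-1}$. Likewise, since $FV=p$, the group $\mathcal G(V\widehat W)$ acts on $\Upsilon$ by $h*\gamma=h\gamma F(h)^{-1}$.

**Proposition 3.1.**

(a) *For any $\gamma\in\Upsilon$, the map $a\mapsto[a]\gamma$ is a bijection $\mathcal G(\mathfrak m)\to\Upsilon/\mathcal G(V\widehat W)$.*

(b) *The map $\vartheta$ induces a bijection $\Xi/\mathcal G(\xi_1\mathfrak n)\to\Upsilon/\mathcal G(V\widehat W)$.*

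*Proof.* (a) Put $\Phi(h)=\gamma F(h)\gamma^{-1}$. By Lemma 2.1, $\Phi(\mathcal G(V\mathfrak b))\subset\mathcal G(\mathfrak b)$ for every ideal $\mathfrak b$ of $W(S)$.

Fix $\kappa\in\mathcal G(\widehat W)$. For $h\in\mathcal G(V\widehat W)$, put $j=\Phi(h)\kappa^{-1}$, and let $j_0$ be its image in $\mathcal G(\mathfrak m)$. The equation $h*(\kappa\gamma)=[a]\gamma$ is equivalent to $a=j_0^{-1}$ and
$$h=\Psi(h):=[j_0^{-1}]\,j .$$
So we must show that $\Psi$ has a unique fixed point in $\mathcal G(V\widehat W(\mathfrak a))$, for each $\mathfrak a=\varpi S$ with $\kappa\in\mathcal G(\widehat W(\mathfrak a))$.

For $n\ge1$ and $i\geq 0$, consider the ideals
$$\mathfrak b_{n,i}=\{x\in\widehat W(\mathfrak a^n):\ x_l\in\mathfrak a^{n+1}\text{ for all }l\ge i\}.$$
Their union over $i$ is $\widehat W(\mathfrak a^n)$, and $\mathfrak b_{n,0}=\widehat W(\mathfrak a^{n+1})$. If $c,c'\in\mathfrak a$ agree modulo $\mathfrak a^n$, then $[c]-[c']\in\mathfrak b_{n,1}$. This is because its $l$-th coordinate is homogeneous of degree $p^l$ and divisible by $c-c'$.

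Suppose $h\equiv h'$ modulo $V\mathfrak b_{n,i}$, with $i\ge1$. Then $j\equiv j'$ modulo $\mathfrak b_{n,i}$, and hence
$$\Psi(h)\equiv\Psi(h')\quad\text{modulo}\quad\mathfrak b_{n,i}\cap VW(S)=V\mathfrak b_{n,i-1}.$$
Thus $\Psi$ preserves congruences modulo $\widehat W(\mathfrak a^n)$, and finitely many iterations improve any such congruence to one modulo $\widehat W(\mathfrak a^{n+1})$. The ideal $\widehat W(\mathfrak a)$ is complete for this filtration. So the iterates $\Psi^t(1)$ converge to the unique fixed point.

(b) Surjectivity follows from (a) with $\gamma\in\vartheta(\Xi)$, since $[a]\in\vartheta(\mathcal G(\mathfrak n))$ by (2.1).

Suppose $\vartheta(g)=h*\vartheta(g')$. Apply the proof of (a) to $\gamma=\vartheta(g)$ and $\kappa=\vartheta(g'g^{-1})$, which lies in some $\mathcal G([\varpi]W(S))$. The ideal $[\varpi]W(S)$ is closed and meets $VW(S)$ in $V([\varpi]^pW(S))$. So all $\Psi^t(1)$, and their limit $h$, lie in $\mathcal G([\varpi]W(S))$. By (2.1), $h$ lifts to $\mathcal G(\xi_1\mathfrak n)$. We may therefore assume $\vartheta(g')=\vartheta(g)$.

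Put $J=\ker\vartheta\subset\xi_1A$. Since $p$ and $[\varpi]$ are nonzerodivisors in $W(S)$, we have $\phi(J)\subset\xi J$ and $J\cap[\varpi^\flat]A=[\varpi^\flat]J$. Thus $g'=\kappa_0g$ with $\kappa_0\in\mathcal G([\varpi^\flat]J)$ for some $\varpi$.

Put $\kappa_{i+1}=g\phi(\kappa_i)g^{-1}$. By Lemma 2.1, $\kappa_i\in\mathcal G([\varpi^\flat]^{p^i}J)$. The product $h'=\kappa_0\kappa_1\cdots$ converges in $\mathcal G(\xi_1\mathfrak n)$, and $h'*g=g'$. ∎

## 4. Witt frames on the local model

Let $R$ be a noetherian adic $O$-algebra with a map $\operatorname{Spf}R\to M_{\mathcal H}$. A *Witt frame* over $R$ is an element $\gamma\in\mathrm{GL}_n(W(R)[1/p])$ such that
$$\gamma(x)\,\vartheta(g)^{-1}\in\mathrm{GL}_n(W(S))$$
whenever $x:R\to S$ is continuous and $\ell(g)$ is the image of $x$ in $M_{\mathcal H}(S)$. If $\operatorname{Spf}R$ is as in (K1), two Witt frames differ by an element of $\mathrm{GL}_n(W(R))$. To see this, apply (K1) to the Witt coordinates of their ratio.

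**Theorem 4.1.** *Witt frames exist Zariski locally on the $p$-adic completion of $M_{\mathcal H}$.*

The ring $\breve{\mathbb Z}_p\otimes O_L$ is a product of discrete valuation rings, and the problem decomposes accordingly. We treat one factor $\Lambda=\breve{\mathbb Z}_p[\pi]$, where $\pi$ is a uniformizer with conjugates $\pi_1,\dots,\pi_e\in O'$. Write $B_\Lambda=B\otimes_{\breve{\mathbb Z}_p}\Lambda$. On this factor, $\mu$ is a tuple $(\mu_1,\dots,\mu_e)$ of dominant minuscule cocharacters of $H$, which we regard as a Chevalley group.

### 4.1. The splitting model

Let $\mathbf Y\to\mathbb A^e=\operatorname{Spec}\breve{\mathbb Z}_p[z_1,\dots,z_e]$ classify chains of $e$ modifications of the trivial $H$-torsor on the $u$-line, the $i$-th of type $\mu_i$ along $u=z_i$. It is an iterated flag bundle. It is covered by affine spaces indexed by tuples $w$ of Weyl group representatives. On such a chart the last torsor is given by
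$$\mathbf g_w^{-1}=w_1n_1\mu_1(u-z_1)\cdots w_en_e\mu_e(u-z_e).\tag{4.1}$$
Here $n_i$ runs through the unipotent group parametrizing the big cell. Let $t_w$ denote the root coordinates of the $n_i$. Put $\Pi_i=\prod_{j>i}(u-z_j)$ and $\Pi=\Pi_0$.

**Lemma 4.2.** *Let $B$ be a $\breve{\mathbb Z}_p[u]$-algebra, and let $y,y'$ be $B$-points of one chart, lying over $z,z'$. Suppose that $\Pi$ is a nonzerodivisor, that $y\equiv y'$ modulo $\Pi$, and that $(u-z_i)B=(u-z_i')B$ for all $i$. Then*
$$\mathbf g_w(y')\,h\,\mathbf g_w(y)^{-1}\in H(B)\quad\text{for all }h\in H(\Pi B).$$
*The corresponding expression for the first $i$ steps lies in $H(\Pi_iB)$.*

*Proof.* Let $\nu$ be minuscule and $c$ a nonzerodivisor. Conjugation by $\nu(c)^{\pm1}$ maps $H(c\mathfrak a)$ into $H(\mathfrak a)$. Indeed, an element of weight $j$ in the augmentation ideal of $\mathcal O(H)$ lies in the $|j|$-th power of that ideal. Now induct on $i$, using $n_i'\equiv n_i$ modulo $\Pi$ and $(u-z_i')/(u-z_i)\equiv1$ modulo $\Pi_i$. ∎

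Let $\widetilde M/O'$ be the fibre of $\mathbf Y$ at $z_i=\pi_i$, with charts $\widetilde M_w$ and special fibre $Y$. By the lemma, the action of the positive loop group on $\widetilde M$ factors through $\mathcal H$.

For $x\in\widetilde M_w(S)$, let $g_w(x)$ be the value of $\mathbf g_w$ at $[t_w(x)^\flat]$, $z_i=[\pi_i^\flat]$ and $u=\pi$. The element $\pi-[\pi_i^\flat]$ generates the kernel of the map $A_\Lambda\to S$ sending $\pi$ to $\pi_i$. The product $\Pi$ is divisible by $\xi$ and equals $\pi^e$ modulo $\mathfrak n$, so it generates $\xi A_\Lambda$.

By Lemma 4.2, $\ell(g_w(x))$ is independent of all choices. We obtain a map $\widetilde M^\diamond\to\mathrm{Gr}_{\mathcal H}$, which identifies the generic fibre with the Schubert variety. By flatness and (K1), it comes from an equivariant projective birational morphism
$$q:\widetilde M\to M_{\mathcal H,O'}.$$
The target is normal, so $q_*\mathcal O=\mathcal O$.

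### 4.2. The special fibre

The variety $Y$ is the usual convolution variety in characteristic $p$. It maps onto the Schubert variety of $\lambda=\sum\mu_i$ in $H(k((u)))/H(k[[u]])$, isomorphically over the open orbit. Let $\bar Y$ be the normalization of that Schubert variety.

**Lemma 4.3.** *The special fibre of $q$ is $Y\to\bar Y$, and $R^1q_*\mathcal O_Y=0$.*

*Proof.* The Demazure resolution of $\bar Y$ has no higher direct images of $\mathcal O$ [FHLR, Thm. 4.1]. By [CR, Thm. 1], the same holds for the resolution $Y\to\bar Y$.

On $Y^{\rm perf}$ we have two chains of lattices of rank $n_0$, one over $\mathcal O[[u]]$ and one over $W(\mathcal O)_\Lambda$. Both are given by (4.1). By the last assertion of Lemma 4.2, their $i$-th members for $i<e$ have the same reduction modulo $u$, respectively $\pi$. The next step modifies both along the same filtration. Hence the two chains have the same determinant line bundle.

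The determinant bundle is ample on both affine Grassmannians (see [BS] for Witt vectors). So $Y\to\bar Y$ and $q$ contract the same curves, and $q|_Y$ factors through a finite map $\bar Y\to M_{\mathcal H,k}$. Thus $R^1q_*\mathcal O_Y=0$. Nakayama's lemma gives $R^1q_*\mathcal O_{\widetilde M}=0$. Therefore $q_*\mathcal O_Y=\mathcal O_{M_{\mathcal H,k}}$, and the finite map is an isomorphism. ∎

### 4.3. Witt frames over $O'$

On the $p$-adic completion of $\widetilde M$, consider the sheaf of rings $\mathcal W=W(\mathcal O)\otimes_{\sigma,\breve{\mathbb Z}_p}\Lambda$. Over $\widetilde M_w$, let $y_w\in\mathbf Y(W(\mathcal O))$ be the point with coordinates $[t_w]$ and $[\pi_i]$. Put
$$\gamma_w=\mathbf g_w(Fy_w)|_{u=\pi}.$$
Here $\Pi$ takes the value $p\epsilon$, with $\epsilon$ a unit defined over $O'$. Indeed, it is the Frobenius image of an element of $VW(O')_\Lambda$, and it reduces to $\pi^e$ over $k$.

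We have $\gamma_w(x)=\vartheta(g_w(x))$, so $\gamma_w$ is a Witt frame on $\widetilde M_w$. On overlaps, $y_w\equiv y_{w'}$ modulo $VW(\mathcal O)$, so $Fy_w\equiv Fy_{w'}$ modulo $p$. By Lemma 4.2, the lattices $\gamma_w^{-1}\mathcal W^{n_0}$ glue to a locally free $\mathcal W$-module $\mathcal V$.

**Lemma 4.4.** *The vector bundle $\mathcal V\otimes_{\mathcal W}\mathcal O_Y$ is trivial locally over $\bar Y$.*

*Proof.* We place the bundle in a family over $\mathbb A^1$. The member at $0$ will descend to $\bar Y$, and loop rotation will permute the other members transitively.

Let $\mathcal E$ be the vector bundle on $\mathbf Y\times\mathbb A^1_u$ attached to the last torsor. Its restriction $\mathcal E_0$ to $Y\times\{0\}$ is pulled back from $\bar Y$.

Let $\mathbf D$ be the dilatation of $\mathbf Y\times_{\mathbb A^e}\mathbf Y\times\mathbb A^1_u$ that makes the ideal of the diagonal divisible by $\Pi$. By Lemma 4.2, the identification of the two pullbacks of $\mathcal E$ away from $\Pi=0$ extends to an isomorphism $\Theta$ over $\mathbf D$. It satisfies the cocycle condition, since it does so after inverting $\Pi$.

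The fibre of $\mathbf D$ at $p=z=u=0$ is the tangent bundle $TY$, with $(f(y')-f(y))/\Pi$ corresponding to $df$. Composition of pairs becomes addition. So $\Theta$ gives an action of the vector group $TY$ on $\mathcal E_0$.

The module $\mathcal V$ is glued from the pullbacks of $\mathcal E$ along the $Fy_w$, using $\Theta$ at the points $(Fy_w,Fy_{w'})$ of $\mathbf D$. Over $\mathcal O_Y$, the point $Fy_w$ becomes the absolute Frobenius $\mathrm{Fr}$. The point of $\mathbf D$ becomes the section $\bar\epsilon^{-1}\tau_{ww'}$ of $\mathrm{Fr}^*TY$, where $\bar\epsilon\in k^\times$ and
$$f(y_{w'})-f(y_w)=V(\tau_{ww'}(f))\quad\text{in }W_2(\mathcal O_Y).$$
The cocycle $\tau$ describes the torsor of local $\breve{\mathbb Z}_p$-morphisms $W_2(Y)\to\mathbf Y_{z=0}$ extending the identity of $Y$. For $c\in\mathbb A^1$, let $\mathcal V_c$ be the twist of $\mathrm{Fr}^*\mathcal E_0$ by $c\tau$. These form a vector bundle on $Y\times\mathbb A^1$, and our bundle is $\mathcal V_{1/\bar\epsilon}$.

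The bundle $\mathcal V_0$ is trivial locally over $\bar Y$, so $R^1q_*\mathcal V_0=0$. By Nakayama's lemma, $R^1q_*$ of the family vanishes near $c=0$. Hence local bases of $\mathcal V_0$ extend to the family. By properness of $Y$, the bundle $\mathcal V_c$ is trivial locally over $\bar Y$ for all $c$ in a Zariski neighbourhood of $0$.

For $s\in k^\times$, scaling $u$ and the $z_i$ by $[s]$ gives an automorphism $r_s$ of $\mathbf Y\times\mathbb A^1_u$. It preserves $\mathcal E$, $\Theta$ and the torsor described by $\tau$, and it induces an automorphism of $\bar Y$. It multiplies $\Pi$ by $[s]^e$. So it rescales the identification of the fibre of $\mathbf D$ with $TY$ by $s^{\pm e}$, and
$$r_s^*\mathcal V_c\cong\mathcal V_{s^{\pm pe}c}.$$
Since $k$ is algebraically closed, the property for one $c\neq0$ implies it for all $c\neq0$. ∎

Let $\operatorname{Spf}R$ be an affine open of the completion of $M_{\mathcal H}$ over whose preimage $\mathcal V\otimes\mathcal O_Y$ is free. Put $R'=R\otimes_OO'$.

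The kernel of $\mathcal W\to\mathcal O_Y$ has a complete filtration by ideals, built from $V$ and the two uniformizers. Its graded pieces are $\mathcal O_Y$-modules, isomorphic to $\mathcal O_Y$ as abelian sheaves. By Lemma 4.3 they have no $H^1$ on the preimage. So a basis of $\mathcal V\otimes\mathcal O_Y$ lifts to a basis of $\mathcal V$ there. Since $q_*\mathcal O=\mathcal O$, the inverse of its matrix is a Witt frame $\gamma'$ over $R'$.

### 4.4. Descent to $O$

We first construct a Witt frame over $O$ near one point. For each cocharacter $\nu$, the polynomial $E_\nu=\prod_{\mu_i=\nu}(u-\pi_i)$ lies in $O[u]$. Let $\tilde E_\nu\in A[u]$ be its monic lift with coefficients $[c^\flat]$, and put
$$g^\circ=\prod_\nu\nu(\tilde E_\nu(\pi))^{-1}.$$
Over $O'$, the elements $\tilde E_\nu(\pi)$ and $\prod_{\mu_i=\nu}(\pi-[\pi_i^\flat])$ agree modulo $\xi$ and modulo $\mathfrak n$, so they differ by a unit. Hence $\ell(g^\circ)$ is a point $m^\circ\in M_{\mathcal H}(O)$, the image of the origin of the chart $w=1$. Also, $\vartheta(g^\circ)$ comes from a fixed matrix $\gamma^\circ$ over $W(O)[1/p]$.

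The orbit map $\mathcal H_{O'}\to\widetilde M$ at that origin is smooth along the special fibre, where it is the orbit map of $u^\lambda$. By Lemma 4.3 and Zariski's main theorem, $q$ is an isomorphism near this orbit. So the orbit map of $m^\circ$ is also smooth along the special fibre.

Let $R^\circ$ be the completion of $R$ at a closed point of this dense orbit. The tautological $R^\circ$-point is $a\,m^\circ$ for some $a\in\mathcal H(R^\circ)$. Lift $a$ to $\tilde a\in\mathcal H(W(R^\circ))$. By Lemma 2.1, $\gamma^\circ F(\tilde a)^{-1}$ is a Witt frame over $R^\circ$.

Now put $R''=R'\otimes_RR'$ and consider the cocycle $c=p_1^*\gamma'\,(p_2^*\gamma')^{-1}$. Over the normal ring $R^\circ\otimes_OO'$, the frame $\gamma'$ differs by an integral matrix from one defined over $R^\circ$. So the Witt coordinates of $c^{\pm1}$ lie in
$$R''[1/p]\cap(R^\circ\otimes_RR'')=R''.$$
The equality holds because $R''$ is free over $R$ and the special fibre of $R$ is integral.

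Thus $c$ defines a torsor over $R$ under $\varprojlim_r\mathrm{GL}_n(W_r(-))$. After shrinking, its $\mathrm{GL}_n$-quotient is trivial. The trivialization lifts through the tower, since the successive kernels are smooth and are vector groups modulo $p$. Modifying $\gamma'$ by this trivialization gives a Witt frame over $R$. This proves Theorem 4.1. ∎

## 5. Charts

Let $U$ be an affine perfect scheme, perfectly of finite type, with a map $U\to X$ represented by $\rho_U\in G(W(\mathcal O(U))[1/p])$. Assume that the map
$$y_U=\ell(\rho_U^{-1}b\phi(\rho_U)):U\to M_k$$
lands in an affine open $\Omega\subset M$ whose completion carries a Witt frame $\gamma_0$, pulled back from $M_{\mathcal H}$. By Theorem 4.1, $X$ has an étale cover by such $U$.

Choose $t=(t_1,\dots,t_s)$ in $\mathcal O(U)$ such that the subring $k[t]$ has perfection $\mathcal O(U)$ and contains the image of $\mathcal O(\Omega)$. Let $U_r$ be the spectrum of the subring $k[t^{1/p^r}]$. Let $N_r=\operatorname{Spf}R_r$ be the completion of $\mathbb A^s_O\times\Omega$ along $U_r$, embedded by $(t^{1/p^r},y_U)$. It is normal and flat, and $R_r=R_0[t^{1/p^r}]$.

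Put $\mathcal M_U(S)=\mathcal M(S)\times_{X(\bar S)}U(\bar S)$. Let $\mathcal M_U^\square(S)$ be the set of triples $(\bar x,g,\rho)$ modulo $\mathcal G(\xi_1A)$, where $\bar x\in U(\bar S)$, the pair $(g,\rho)$ is as in (K3), and $\rho$ maps into $\rho_U(\bar x)\,\mathcal G(pW(\bar S))$.

An element $a\in\mathcal G(\mathfrak m)$ acts through any $h\in\mathcal G(A)$ with $\theta\phi(h)=a$. This action is free, with quotient $\mathcal M_U(S)$. The map $\ell:\mathcal M^\square_U\to M$ is well defined and equivariant. Finally, put
$$P(S)=\{(z,(\bar x,g,\rho))\in S^s\times\mathcal M_U^\square(S):\ z\bmod\mathfrak m=t^{1/p^r}(\bar x)\}.$$
It maps to $N_r(S)$ by $(z,\ell(g))$.

**Proposition 5.1.** *For large $r$, there is an isomorphism $P\cong N_r\times\widehat{\mathcal G}$ over $N_r$.*

The proof applies equally to $\mathcal H$ in place of $\mathcal G$. It needs two lemmas.

### 5.1. Algebraic functions

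Let $R$ be a noetherian adic $O$-algebra with a finite tuple $t$ of elements, and put $R_r=R[t^{1/p^r}]$. A *marked point* is a continuous map $x:R\to S$ together with a choice of $t(x)^\flat$. A *function* $f$ assigns to each marked point, naturally, an element $f(x)\in\bar A$.

Call $f$ *algebraic of level $r$* if there is $a\in W(R_r)$ with $\theta_\infty f(x)\equiv a(x)$ modulo $\widehat W$ for all $x$. Let $\mathcal A$ be the ring of functions $f$ such that each $\phi^j(f)$, $j\in\mathbb Z$, is algebraic of some level. It contains $\breve{\mathbb Z}_p$ and all $[t_i^\flat]^{1/p^j}$. Let $\mathfrak k\subset p\bar A$ be the kernel of $\theta_\infty:\bar A\to W(S)/\widehat W$.

**Lemma 5.2.**

(a) *If $f\in\mathcal A$ takes values in $p\bar A$, then $f/p\in\mathcal A$.*

(b) *The pair $(\mathcal A,p\mathcal A)$ is henselian.*

(c) *Given $f\in\mathcal A$ and $c\ge0$, the following holds for large $r$: if marked points $x,x'$ induce the same map $R_r\to S$, then $f(x)-f(x')\in p^c\mathfrak k$.*

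*Proof.* For $y\in A$ we have
$$\theta_\infty(\xi y)=V(u_0\,\theta_\infty\phi(y)).\tag{5.1}$$

(a) Let $a$ represent $\phi^{j-1}(f)$. Its zeroth coordinate $a_0$ takes values in $\mathfrak m$, so $a-[a_0]=V(a')$ is also a representative. By (5.1), $u_0^{-1}a'$ represents $\phi^j(f/p)$.

(b) By Gabber's criterion, we must invert elements of $1+p\mathcal A$, and find a root in $1+p\mathcal A$ of any monic polynomial congruent to $T^j(T-1)$ modulo $p$. Both problems have unique solutions in $\bar A$, in $W(R_r)$ and in $W(S)/\widehat W$. So the pointwise solution is algebraic, and so are its Frobenius twists.

(c) Equation (5.1) gives $\phi(\mathfrak k)\subset p\mathfrak k$. Choose $r$ so that $\phi^{-c}(f)$ is algebraic of level $r$. ∎

### 5.2. Descent modulo $\widehat W$

We use the following observation twice.

$(*)$ If $T'\to\operatorname{Spec}B$ is a proper surjection of reduced noetherian schemes, the functions on $T'$ that are constant on geometric fibres form a finite radicial extension of $B$.

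**Lemma 5.3.** *Let $R$ be normal, flat and formally of finite type over $O$. Let $T'\to\operatorname{Spec}R$ be a projective surjection with $T'$ reduced. Let $\operatorname{Spf}R_w$ be finitely many affine opens covering its formal completion.*

*Let $h_w\in W(R_w)$ have topologically nilpotent coordinates. Suppose $h_w(x)\equiv h_{w'}(x')$ modulo $\widehat W$ whenever $x,x'$ lie over the same $S$-point of $R$. Then there is $a\in W(R)$ with $a(x)\equiv h_w(x)$ modulo $\widehat W$ for all $w$ and $x$.*

*Proof.* In a reduced $O$-algebra formally of finite type, a sequence tends to $0$ if it does so at every point with values in a valuation ring $O_C$. This follows from the finiteness of the set of Rees valuations of an ideal of definition $I$, and the inclusion $\overline{I^{j+c}}\subset I^j$ for a fixed $c$.

Let $T''=(T'\times_RT')_{\rm red}$. By (2.2), the differences $p_1^*h_{w,i}-p_2^*h_{w',i}$ therefore tend to $0$ on the completion of $T''$ as $i\to\infty$. In particular, for each $j$, the $h_{w,i}$ glue modulo $I^j$ once $i$ is large. By the theorem on formal functions, in its Mittag-Leffler form, there are $b_i\in H^0(T',\mathcal O)$ with $b_i-h_{w,i}\to0$ for all $w$.

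Then $(p_1^*-p_2^*)b_i\to0$ in the finite $R$-module $H^0(T'',\mathcal O)$. The kernel of $p_1^*-p_2^*$ is $R$, by $(*)$, since $R$ is normal with generic characteristic $0$. By Artin–Rees there are $a_i\in R$ with $a_i-b_i\to0$. After replacing finitely many $a_i$ by $0$, all of them are topologically nilpotent. Now (2.2) shows that $a=(a_i)$ works. ∎

### 5.3. Proof of Proposition 5.1

*Step 1: the fibres.* Form $\mathcal A$ for $(R_0,t)$. Reduction modulo $p$ gives a surjection $\mathcal A\to\mathcal O(U)$, whose kernel is $p\mathcal A$ by Lemma 5.2(a). So the $p$-adic completion of $\mathcal A$ is $W(\mathcal O(U))$.

By Lemma 5.2(b) and Elkik approximation [GR, Prop. 5.4.21], $G(\mathcal A[1/p])$ is dense in $G(W(\mathcal O(U))[1/p])$. Choose $\boldsymbol\rho\in G(\mathcal A[1/p])$ mapping into $\rho_U\,\mathcal G(pW(\mathcal O(U)))$, and put $\boldsymbol\beta=\boldsymbol\rho^{-1}b\phi(\boldsymbol\rho)$.

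Let $x$ be a marked point, with image $m\in M(S)$. In the fibre of $P(S)\to N_r(S)$ over $x$, we can use $\mathcal G(\xi_1A)$ to arrange $\rho=\boldsymbol\rho(x)$. The remaining freedom is $\mathcal G(\xi_1\mathfrak n)$. By Proposition 3.1(b), the fibre is
$$\Upsilon_x/\mathcal G(V\widehat W),\qquad\Upsilon_x:=\Upsilon(\boldsymbol\beta(x),m).\tag{5.2}$$

*Step 2: independence of the marking.* Apply Lemma 5.2(c) to the entries of $\boldsymbol\rho$ in a closed embedding of $\mathcal G$ into a general linear group. For large $r$, two markings over the same point of $N_r$ then satisfy $\boldsymbol\rho(x')^{-1}\boldsymbol\rho(x)\in\mathcal G(\mathfrak k)$.

Lift this element to $h\in\mathcal G(\xi_1A)$. Then $\vartheta(h)\in\mathcal G(V\widehat W)$, and $h$ carries one normalization to the other. So the set $\Upsilon_x$ and the identification (5.2) depend only on $x\in N_r(S)$.

By Proposition 3.1(a), it remains to choose $\gamma_x\in\Upsilon_x$ naturally in $x$. The Witt frame $\gamma_0$ gives a well-defined discrepancy
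$$\eta(x)=\gamma_0(x)\gamma^{-1}\in\mathrm{GL}_n(W(S)/\widehat W),\qquad\gamma\in\Upsilon_x .$$

*Step 3: $\eta$ is algebraic on a cover.* From now on $\widetilde M$ is the product of the splitting models of all the factors. Form the ring $\mathcal A'$ of §5.1 for $N_0\times_{M_{\mathcal H}}\widetilde M_w$ and the tuple $(t,t_w)$.

At a marked point, take $g\in\Xi(\boldsymbol\beta,m)$. Then $g_wg^{-1}\in\mathcal H(A)$, and its image in $\mathcal H(\bar A)$ is $\bar g_w\boldsymbol\beta^{-1}$. By (4.1), the entries of $\bar g_w$ are polynomials in $[t_w^\flat]$ over $\breve{\mathbb Q}_p$. So the entries of $\bar g_w\boldsymbol\beta^{-1}$ lie in $\mathcal A'[1/p]$, and hence in $\mathcal A'$ by Lemma 5.2(a). Now
$$\eta=(\gamma_0\gamma_w^{-1})\cdot\vartheta(g_wg^{-1}).$$
The first factor is a ratio of Witt frames on an open subset of $\widetilde M$, so it is integral. Thus the entries of $\eta$ are algebraic of some level, which we may take to be $r$.

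Normalize $\widetilde M$ in the field generated by $p^r$-th roots of all the $t_w$. Pull back to $\operatorname{Spec}R_r$ and pass to the reduced scheme. We obtain a projective surjection $T'\to\operatorname{Spec}R_r$. On the charts of its completion, the entries of $\eta$ are represented by Witt vectors.

*Step 4: $\eta$ is algebraic on $N_r$.* Modulo topologically nilpotent elements, the coordinates of these Witt vectors glue to functions that are constant on the geometric fibres over $U_r$. By $(*)$, they all lie in a single $\mathcal O(U_{r'})$.

Replace $r$ by $r'$, and subtract suitable elements of $W(R_r)$. The coordinates are then topologically nilpotent, so Lemma 5.3 applies. Every $S$-point of $N_r$ lifts to $T'$ by the valuative criterion. Hence there is a matrix $a$ over $W(R_r)$ with $a(x)\equiv\eta(x)$ modulo $\widehat W$ for all $x\in N_r(S)$.

*Step 5: the section.* Each $a(x)$ is invertible, and $a(x)^{-1}\gamma_0(x)\in\mathrm{GL}_n(\widehat W)\Upsilon_x$. By Lemma 2.3, $\operatorname{Lie}\mathcal G$ has a complement $\mathfrak s$ in $\mathrm M_n(\mathbb Z_p)$. The multiplication map $(1+\mathfrak s)\times\mathcal G\to\mathrm M_n$ is étale along the identity. So there is a unique $\gamma_x\in\Upsilon_x$ with
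$$a(x)^{-1}\gamma_0(x)\gamma_x^{-1}\in1+\mathfrak s\otimes\widehat W .$$
Uniqueness makes $\gamma_x$ natural in $x$. ∎

## 6. Proof of Theorem 1.1

Assume now that $U\to X$ is étale. The formal group $\Gamma=\widehat{\mathbb G}_a^s\times\widehat{\mathcal G}$ acts on $P$, the first factor by translating $z$. The action on $S$-points is free, and
$$P(S)/\Gamma(S)=\mathcal M_U(S).$$
By Proposition 5.1 and (K1), this is an action on the formal scheme $P=N_r\times\widehat{\mathcal G}$. Test rings do not detect infinitesimal stabilizers in characteristic $p$, so we must exclude them separately.

### 6.1. The action is infinitesimally free

**Lemma 6.1.** *For each $x\in P(k)$, the orbit map $\Gamma_k\to P$ is injective on tangent spaces.*

*Proof.* Projecting to $z$ reduces us to the action of $\widehat{\mathcal G}$ on the fibre over an $O$-point of $\mathbb A^s$. Let $\beta\in G(\breve{\mathbb Q}_p)$ be the value of $\rho_U^{-1}b\phi(\rho_U)$ at $x$, and put $y=\ell(\beta)$. That fibre represents
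$$D_{\mathcal G}(S)=\coprod_{m\in\widehat M_y(S)}\Xi(\beta,m)/\mathcal G(\xi_1\mathfrak n).$$
Proposition 5.1, applied to $\mathcal H$ and $U=\operatorname{Spec}k$, gives $D_{\mathcal H}\cong\widehat M_{\mathcal H,y}\times\widehat{\mathcal H}$. By (K1), $D_{\mathcal G}\to D_{\mathcal H}$ is an equivariant map of formal schemes. By Lemma 2.3, it suffices to treat $\mathcal H$.

Let $v\in\operatorname{Lie}\mathcal H_k$ be in the kernel. Then $v$ fixes $y$ to first order. We claim that there is $h(\tau)\in\mathcal H(\breve{\mathbb Z}_p[[\tau]])$ such that $h(0)=1$, its reduction $a(\tau)$ modulo $p$ has tangent vector $v$, and $h'=\beta h\beta^{-1}$ is integral.

To see this, work with one factor, as in §4. By the Cartan decomposition we may assume $y=\pi^\nu$. The maximal torus of $H_k$ has a fixed point in $q^{-1}(y)$, and this point is the origin of a chart. By (4.1) and Lemma 4.3, $y$ therefore maps to $u^\nu$ in the equal-characteristic Grassmannian. So the component of $v$ along each root $\alpha$ is divisible by $u^{\max(0,\langle\alpha,\nu\rangle)}$. A product of curves in the torus and the root groups, with the corresponding divisibility by $\pi$, gives $h$.

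Take $S=O_C$, where $C$ is a completed algebraic closure of $k((\tau))$. Then $A=W(S)$ and $\vartheta=\phi$. At the constant point $y$, the section of §5 is $\gamma_y=\vartheta(\beta)$. Indeed, the coordinates of their ratio are topologically nilpotent functions on $\operatorname{Spd}k$, so they vanish.

The element $a(\tau)$ sends the base point $g=\beta$ to
$$g=\phi^{-1}\bigl(h([\tau])\bigr)\,h'([\tau])^{-1}\beta .$$
Thus $\vartheta(g)=\kappa\gamma_y$, where
$$\kappa=h([\tau])\,\phi\bigl(h'([\tau])\bigr)^{-1}\equiv[a(\tau)]\pmod{\widehat W(\tau^2S)}.$$
In the proof of Proposition 3.1(a), we then have $\Psi(1)\equiv1$ modulo $\widehat W(\tau^2S)$. The fixed point satisfies the same congruence. So $g$ has coordinates $(y,a')$ with $a'\equiv a(\tau)$ modulo $\tau^2$. The derivative of the orbit map therefore sends $v$ to $(0,v)$, and $v=0$. ∎

### 6.2. The quotient

**Proposition 6.2.** *The functor $\mathcal M_U$ is represented by an affine formal scheme $\mathscr M_U$, formally of finite type over $O$. The perfection of its reduced scheme is $U$. Its completed local ring at $x\in U(k)$ is isomorphic to $\widehat{\mathcal O}_{M,y_U(x)}$. In particular, $\mathscr M_U$ is normal and flat.*

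*Proof.* Write $P=\operatorname{Spf}B$. Let $I$ be the largest ideal of definition, so that $\bar B=B/I=\mathcal O(U_r)$. Write $\Gamma=\operatorname{Spf}O[[v_1,\dots,v_l]]$, where $l=s+d$. Restricting the action to the reduced scheme gives
$$\alpha:B\to\bar B[[v]].$$

*Step 1: $\alpha$ is finite and radicial.* We first show that $\Gamma(O_C)\times U(O_C)\to P(O_C)$ is injective for $C$ of characteristic $p$. By (K4), the composite $U^\diamond\to P^\diamond\to\mathcal M$ comes from a map $U\to X$. Applying $\mathrm{sp}$ shows that this is the given map.

If $\gamma x=\gamma'x'$, then $x$ and $x'$ therefore have the same image in $X(O_C)$. They also have the same reduction in $U$. Since $U\to X$ is étale, $x=x'$, and then $\gamma=\gamma'$.

Continuous $O_C$-points detect nilpotence in the rings at hand. By the injectivity just proved, every point killing $\alpha(I)$ kills $v$. So $\alpha(I)$ generates an ideal of definition, and $\alpha$ is finite. The same argument applied to $\bar B[[v]]\otimes_B\bar B[[v]]$ shows that $\alpha$ is radicial. Hence there are $c\ge0$ and $f_1,\dots,f_l\in I$ with
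$$\alpha(f_i)=v_i^{p^c}.$$

*Step 2: a finite flat slice.* Put $B'=B/(f_1,\dots,f_l)$ and $P'=\operatorname{Spf}B'$. The pullback of $f_i$ under the action is congruent to $v_i^{p^c}$ modulo $IB[[v]]$. So the projection
$$\{(\gamma,x)\in\Gamma\times P:\ \gamma x\in P'\}\to P\tag{6.1}$$
is finite free of rank $p^{cl}$.

Restricting to $P'$ gives a finite free groupoid $\operatorname{Spec}C'\rightrightarrows\operatorname{Spec}B'$. The map $B'\otimes B'\to C'$ is surjective modulo each maximal ideal of the first factor, by Lemma 6.1. So it is surjective, and the groupoid is an equivalence relation. By [SGA3, V, Thm. 4.1], $B'$ is finite locally free over the invariant ring $B_0$, and $C'=B'\otimes_{B_0}B'$.

In particular $B_0$ is noetherian, and it is a direct summand of $B'$. The characteristic polynomial of $f\in B'$ over $B_0$ is congruent to $(T-f)^{p^{cl}}$ modulo $I$. Hence $I_0=B_0\cap IB'$ generates an ideal of definition of $B'$, and $B_0$ is $I_0$-adically complete. Also, $B_0/I_0\subset\bar B$ is of finite type and has the same perfection.

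Put $\mathscr M_U=\operatorname{Spf}B_0$. Finite locally free covers of test rings have sections. Applying this to $B'/B_0$ and to (6.1) gives
$$\mathscr M_U(S)=P(S)/\Gamma(S)=\mathcal M_U(S).$$

*Step 3: the local rings.* Put $y=y_U(x)$. By Proposition 5.1,
$$\widehat P_x\cong\widehat M_y\times\widehat{\mathbb A}^l .$$
The tangent space of $P_k$ at $x$ has two subspaces of dimension $l$: the tangent space to the fibre over $y$, and the tangent space to the orbit. Since $k$ is infinite, we can choose $l$ functions vanishing at $x$ whose differentials restrict to a basis on both. Let $\Sigma\subset\widehat P_x$ be their zero locus. By the formal implicit function theorem,
$$\Sigma\xrightarrow{\sim}\widehat M_y,\qquad\Gamma\times\Sigma\xrightarrow{\sim}\widehat P_x .$$

The resulting projection $\widehat P'_x\to\Sigma$ is the base change of (6.1) to $\Sigma$, so it is finite free. The equivalence relation it defines is the completion of the one in Step 2. Hence $\Sigma$ is the quotient, and $\widehat{\mathscr M}_{U,x}\cong\Sigma\cong\widehat M_y$. ∎

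### 6.3. Gluing

Choose an étale cover of $X$ by charts $U$. Then $\coprod_U\mathscr M_U^\diamond\to\mathcal M$ is surjective.

For two charts $U,U'$, the fibre product over $\mathcal M$ is $\mathcal M_{U\times_XU'}$. Since $(S,\mathfrak m)$ is henselian, it is represented by the étale formal scheme over $\mathscr M_U$ that corresponds to $U\times_XU'\to U$. It is likewise represented by an étale formal scheme over $\mathscr M_{U'}$. These two agree by (K1). We obtain an étale equivalence relation on $\coprod_U\mathscr M_U$.

Étale maps preserve the largest ideals of definition. Modulo their $j$-th powers, the quotients are therefore algebraic spaces $\mathscr M_j$, locally of finite type over $O$, which form a system of thickenings. The map $X\to\mathscr M_j$ is an integral universal homeomorphism. An algebraic space that receives an integral surjection from an affine scheme is affine [Ry, Thm. 8.1]. So each $\mathscr M_j$ is a scheme.

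Thus $\mathscr M=\varinjlim_j\mathscr M_j$ is a formal scheme, étale covered by the $\mathscr M_U$. The v-sheaves $\mathscr M^\diamond$ and $\mathcal M$ are quotients by the same relation, so they agree. Proposition 6.2 gives normality, flatness and (B). Uniqueness is (K1). This proves Theorem 1.1. ∎
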